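\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\si}{\mathfrak{s}_{\delta}}
\newcommand{\co}{\mathfrak{c}_{\delta}}
\newcommand{\LP}{\Lambda_{Poi}}
\newcommand{\LS}{\Lambda_{LS}}

\title{Sharp Log-Sobolev Inequalities Subject to\\
Curvature-Dimension-Diameter Conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the best log-Sobolev constant valid on all geodesically convex
weighted Riemannian manifolds satisfying $CDD(K,N,D)$, for every $K\in\R$,
$D\in(0,\infty]$ and $1\neq N\in(-\infty,1)\cup[n,\infty]$. For $N>1$ it equals
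the sharp Poincar\'e constant $\lambda_{K,N,D}$; in particular it is $\pi^2/D^2$
when $K=0$. For $N<1$ it is zero. This strengthens the Poincar\'e inequalities of
Kr\"oger, Bakry--Qian and Calderon, replaces Calderon's log-Sobolev estimate,
which is sharp up to numeric factors, by the exact value, and answers a question
of Cavalletti and Mondino. The same method gives a log-Sobolev form of the
fundamental gap theorem, with constant $3\pi^2/D^2$. We also compute
$\lambda_{K,N,D}$ in the remaining range $N\in(0,1)$.
\end{abstract}

\section{Introduction}

\subsection{Curvature-Dimension-Diameter conditions}

A \emph{convex weighted Riemannian manifold} (CWRM) is a triple
$(M^n,\mathfrak g,\mu)$ in which $M$ is complete and connected, possibly with
boundary, $int(M)$ is geodesically convex, and $\mu=e^{-V}\mu_{\mathfrak g}$ is a
probability measure with $V$ smooth. It satisfies $CDD(K,N,D)$ if
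$diam(M)\le D$ and
\[
Ric_{\mathfrak g}+\nabla^2V-\frac{1}{N-n}\nabla V\otimes\nabla V\ \ge\ K\mathfrak g ,
\]
where $N=n$ requires $V$ to be constant. Throughout, $K\in\R$, $D\in(0,\infty]$
and $1\ne N\in(-\infty,1)\cup[n,\infty]$.

\subsection{Functional inequalities}

Let $\LP(M)$ and $\LS(M)$ be the largest constants for which
\[
\LP\, Var_\mu(f)\le\int|\nabla f|^2d\mu,\qquad
\frac{\LS}{2}\,Ent_\mu(f^2)\le\int|\nabla f|^2d\mu
\]
hold for all bounded Lipschitz $f$. Here $|\nabla f|$ is the local Lipschitz
constant and $Ent_\mu(g)=\mu(g\log g)-\mu(g)\log\mu(g)$. Linearization gives
$\LS\le\LP$. If $J$ is a density on an interval, $\LP(J)$ and $\LS(J)$ refer to
the probability measure proportional to $J\,dx$; both are $0$ by convention if
$J$ is not integrable. We study the sharp bounds
\[
\lambda_{K,N,D}:=\inf\LP(M),\qquad \rho_{K,N,D}:=\inf\LS(M),
\]
the infima being over all CWRMs satisfying $CDD(K,N,D)$, in all dimensions $n$
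permitted by $N$.

\subsection{Comparison with 1-dimensional problems}

Put $\delta=K/(N-1)$. Let $l_\delta=\pi/\sqrt\delta$ if $\delta>0$ and
$l_\delta=\infty$ otherwise, and let $D_\delta=\min\{D,l_\delta\}$. Let $\si$
solve $\si''+\delta\si=0$, $\si(0)=0$, $\si'(0)=1$, and let $\co=\si'$. The
\emph{symmetric model} is the density
\[
W_{K,N,D}(x):=\begin{cases}\co(x)^{N-1}&N\neq\infty,\\ e^{-Kx^2/2}&N=\infty,\end{cases}
\qquad |x|<D_\delta/2 .
\]

\begin{thm}[Kr\"oger \cite{Kro}, Bakry--Qian \cite{BQ}, Calderon \cite{Cal}]
\label{thm:old}
We have $\lambda_{K,N,D}=\LP(W_{K,N,D})$ for $N>1$, and also for $N\le-1$ when
$D<l_\delta$. For $N\in[-1,0]$ and $D<l_\delta$ we have
$\lambda_{K,N,D}=\lim_{\epsilon\to0+}\LP(\si^{N-1}1_{[\epsilon,\epsilon+D]})$.
\end{thm}

The case $K=0$, $N=n$ is the bound $\pi^2/D^2$ of Payne--Weinberger \cite{PW}
and Zhong--Yang \cite{ZY}. The statements for $N\le0$ are due to Calderon.

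Less was known about $\rho_{K,N,D}$. For $K>0$, $N>1$ and $D\ge l_\delta$ it equals
$KN/(N-1)$, by Bakry--\'Emery \cite{BE}. Non-sharp bounds involving the diameter
were obtained by Chung--Yau \cite{CY}, Wang \cite{Wan} and E.~Milman \cite{Mil1},
among others. Cavalletti and Mondino \cite[\S1.3]{CM} reduced the problem to an
infimum over 1-dimensional densities, and posed its evaluation as an open
problem. Calderon \cite[Chapter 7]{Cal} proved that $\rho_{K,\infty,D}$ and
$\lambda_{K,\infty,D}$ agree up to universal factors. Our main result is that they
are equal, and that the same holds for every $N>1$.

\begin{thm}\label{thm:main}
\begin{enumerate}
\item If $N>1$, every CWRM satisfying $CDD(K,N,D)$ has
$\LS(M)\ge\LP(W_{K,N,D})$, and
\[
\rho_{K,N,D}=\lambda_{K,N,D}=\LP(W_{K,N,D}).
\]
\item If $N>1$ and $D<\infty$, the inequality
$\frac12\lambda_{K,N,D}\,Ent_\mu(f^2)\le\int|\nabla f|^2d\mu$ is strict for every
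non-constant Lipschitz function $f$.
\item If $N<1$ then $\rho_{K,N,D}=0$, for all $K$ and $D$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:geom}
\begin{enumerate}
\item A closed Riemannian manifold with $Ric\ge0$ and diameter $D$, equipped with
its normalized volume, has $\LS\ge\pi^2/D^2$. Equality holds if and only if it is
a circle.
\item An essentially non-branching $CD^*(K,N)$ metric probability space with
$1<N<\infty$ and diameter $D<\infty$ has $\LS\ge\lambda_{K,N,D}$.
\end{enumerate}
\end{cor}

The proof uses the curvature only through a two-point inequality, and so it has a
Euclidean counterpart. Call $W$ \emph{admissible} if it is a smooth, positive,
even, bounded and integrable function on $(-L/2,L/2)$, where $L\in(0,\infty]$.

\begin{thm}\label{thm:euclid}
Let $W$ be admissible and let $\Omega\subset\R^n$ be open and convex, with
$diam(\Omega)\le L$. Let $\mu=e^{-V}dx$ be a probability measure on $\Omega$ with
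$V$ smooth and
\[
\Big\langle\nabla V(y)-\nabla V(x),\frac{y-x}{|y-x|}\Big\rangle\ \ge\
-2\,\frac{W'}{W}\Big(\frac{|y-x|}{2}\Big)\qquad(x\neq y).
\]
Then $\LS(\Omega,\mu)\ge\LP(W)$.

In particular, let $\Omega$ be smooth and uniformly convex with diameter $D$, and
let $\phi_0$ be the normalized Dirichlet ground state of $-\Delta+U$, with $U$
convex and smooth on $\overline\Omega$. Then
$\LS(\Omega,\phi_0^2dx)\ge3\pi^2/D^2$, and this constant is sharp.
\end{thm}

The last statement implies the fundamental gap theorem of Andrews and Clutterbuck
\cite{AC1}, whose log-concavity estimate it uses. It improves the log-Sobolev
constant $2\pi^2/D^2$ of Gong--Li--Luo \cite{GLL}.

For $N<1$ only weaker inequalities survive. Theorem \ref{thm:old} leaves out
$N\in(0,1)$, a range in which a non-sharp Poincar\'e inequality was proved by
E.~Milman \cite{Mil2} for $K>0$. We settle this range as well. For
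$0<d\le l_\delta$ put
\[
\kappa(d):=\inf_{\Psi}\frac{\int_0^d\Psi'^2\,\si^{1-N}dx}{\int_0^d\Psi^2\,\si^{1-N}dx},
\]
the infimum being over non-zero Lipschitz $\Psi$ with compact support in $[0,d)$.
This is the first Dirichlet eigenvalue of a ball of radius $d$ in the space form
of curvature $\delta$ and (fractional) dimension $2-N$.

\begin{thm}\label{thm:poi}
Let $N\in[-1,1)$. Then $\lambda_{K,N,D}=\kappa(D)$ if $D\le l_\delta$, and
$\lambda_{K,N,D}=0$ if $D>l_\delta$.
\end{thm}

Thus $\lambda_{0,N,D}=j_{-N/2}^2/D^2$, where $j_\nu$ is the first positive zero of
the Bessel function of order $\nu$, and $\lambda_{K,N,\infty}=K(1-N)/4$ for $K>0$.
For $N\in[-1,0]$ this identifies the limit in Theorem \ref{thm:old}. For
$N\in(0,1)$ that limit is no longer the sharp bound: when $K=0$ it equals
$j_{N/2}^2/D^2$, which is larger.

Finally, for $N<-1$ the Poincar\'e inequality can still be strengthened. The
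following result also applies to $N>1$, where it reaches exponents $q>2$ if $N$ is
finite.

\begin{thm}\label{thm:sob}
Let $D<\infty$ and $|N|>1$. Let $q>1$, $q\neq2$, satisfy
$\frac{q-1}{q+2}\le\frac14+\frac1{2(N-1)}$. Then under $CDD(K,N,D)$
\begin{equation}\label{eq:sob}
\Big(\frac{\pi^2}{D^2}+\frac K2\Big)\frac{\|f\|_q^2-\|f\|_2^2}{q-2}
\le\int|\nabla f|^2d\mu
\end{equation}
for all Lipschitz $f$. When $K=0$ the constant is sharp.
\end{thm}

For $N<-1$ the admissible range is $1<q\le(6N-2)/(3N-5)$.

\subsection{The method and the structure of this work}

As in \cite{Kla,CM,Cal}, we first localize to dimension 1 (Section
\ref{sec:loc}). Following Rothaus \cite{Rot}, a failure of the log-Sobolev
inequality produces a solution $f$ of a non-linear Euler--Lagrange equation.
In terms of $u=\log f$, the only non-linear term in that equation is $u'^2$. This
term takes the same value at any two points which realize the modulus of
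continuity of $u$, so it cancels. The modulus of continuity then turns out to be a
test function for the \emph{Poincar\'e} inequality of the symmetric model (Section
\ref{sec:1d}).

The two-point technique comes from the linear theory of Chen--Wang \cite{CW} and
Andrews--Clutterbuck \cite{AC1,AC2}. That the modulus of continuity is itself a
subsolution of a 1-dimensional equation was observed by Li \cite{Li}. Wang
\cite{Wan} had already applied coupling methods to log-Sobolev extremals.

Section \ref{sec:LS} proves the log-Sobolev inequalities, Section \ref{sec:neg}
treats $N<1$, and Section \ref{sec:sob} proves Theorem \ref{thm:sob}.

\section{The localization theorem and functional inequalities}\label{sec:loc}

\begin{defn}
A $CDD(K,N,D)$-\emph{needle} is a positive $C^2$ probability density $J$ on an
open interval of length at most $D$, such that $\beta:=J'/J$ satisfies
\begin{equation}\label{eq:CD}
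\beta'+\frac{\beta^2}{N-1}\le-K .
\end{equation}
\end{defn}

A compact interval with a smooth positive density is a CWRM, and for it
\eqref{eq:CD} is exactly the curvature condition.

\begin{thm}[Klartag \cite{Kla}]\label{thm:loc}
Let $M$ be a CWRM satisfying $CDD(K,N,D)$, and let $h\in C_c(M)$ have
$\int h\,d\mu=0$. Then there are a set $\mathcal T\subset M$, outside of which
$h=0$ a.e., and a disintegration $\mu|_{\mathcal T}=\int\mu_\alpha\,d\zeta(\alpha)$,
with the following property. For $\zeta$-a.e.\ $\alpha$, the measure $\mu_\alpha$
is the image of a $CDD(K,N,D)$-needle $J_\alpha$ under a unit-speed minimizing
geodesic, and $\int h\,d\mu_\alpha=0$.
\end{thm}

Klartag's theorem is applied here to $int(M)$, for $n\ge2$. For $n=1$ the
statement is elementary. An interval is its own needle, and a circle splits into
two half-circles on which $h$ has mean zero, by the intermediate value theorem.

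\begin{lem}\label{lem:red}
Suppose that the Poincar\'e inequality, the log-Sobolev inequality, or the
inequality \eqref{eq:sob}, holds with a constant $C$ for the normalized
restriction of every $CDD(K,N,D)$-needle to every compact subinterval. Then it
holds with constant $C$ on every CWRM satisfying $CDD(K,N,D)$.
\end{lem}

\begin{proof}
By exhaustion the inequality holds on every needle. In the last two cases we may
assume $f\ge0$. Normalize $f$ by $\int h\,d\mu=0$, where $h$ is $f$, $f^2-1$ or
$f^q-1$ respectively. The inequality then reads
$C\int\Phi(f)\,d\mu\le\int|\nabla f|^2d\mu$, where $\Phi(f)$ is $f^2$,
$f^2\log f$ or $(1-f^2)/(q-2)$. Note that $\Phi(f)=0$ wherever $h=0$.

Suppose $h$ has compact support. Apply Theorem \ref{thm:loc}, and let $f_\alpha$
denote $f$ read along the $\alpha$-th geodesic. Almost every $f_\alpha$ inherits
the normalization, so
\begin{equation}\label{eq:chain}
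C\int\Phi(f)\,d\mu=C\iint\Phi(f_\alpha)J_\alpha\,dx\,d\zeta
\le\iint f_\alpha'^2J_\alpha\,dx\,d\zeta\le\int|\nabla f|^2d\mu .
\end{equation}
This covers $D<\infty$, where $M$ is compact. If $M$ is not compact, take
compactly supported cut-offs $\chi_k\uparrow1$ with $|\nabla\chi_k|\le1/k$. Apply
\eqref{eq:chain} to $\chi_k(f-c_k)$ in the Poincar\'e case and to
$1+\chi_k(c_kf-1)$ in the log-Sobolev case, with $c_k\to0$, resp.\ $c_k\to1$,
chosen to restore the normalization. Then let $k\to\infty$.
\end{proof}

\section{The 1-dimensional problem}\label{sec:1d}

In this section $W$ is admissible on $(-L/2,L/2)$ and $T:=W'/W$.

\subsection{A two-point form of the curvature condition}

\begin{defn}
A positive $C^2$ density $J$ on an interval of length at most $L$ is
\emph{$W$-concave} if $\beta=J'/J$ satisfies
\begin{equation}\label{eq:two}
\beta(z+r)-\beta(z-r)\le2T(r)
\end{equation}
whenever $r>0$ and $z\pm r$ are interior points of the interval.
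\end{defn}

For $N>1$, the model $W_{K,N,D}$ is admissible with $L=D_\delta$, unless $K\le0$
and $D=\infty$. The next lemma is standard (cf.\ \cite{AC2}), but we need its
equality case.

\begin{lem}\label{lem:two}
Let $N>1$ and let $W=W_{K,N,D}$ be admissible. Then every $CDD(K,N,D)$-needle is
$W$-concave. If equality holds in \eqref{eq:two} at $(z,r)$, then
$\beta(z+r)+\beta(z-r)=2\beta(z)$.
\end{lem}

\begin{proof}
For $N=\infty$, integrate $\beta'\le-K$. Equality forces $\beta$ to be affine on
$[z-r,z+r]$.

For $N<\infty$ let $r<l_\delta/2$ and $\chi(x)=\co(x-z)$. By \eqref{eq:CD},
\[
(\chi^2\beta)'\le(N-1)(\chi\chi')'-\frac{(\chi\beta-(N-1)\chi')^2}{N-1}.
\]
Integration over $[z-r,z+r]$ gives \eqref{eq:two}. Equality forces
$\beta(z+t)=T(t)$ for $|t|\le r$, and $T$ is odd. If $\delta>0$ then
$T(r)\to-\infty$ as $r\uparrow l_\delta/2$, so the needle has length at most
$l_\delta$.
\end{proof}

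\subsection{The Euler--Lagrange equation}

\begin{lem}\label{lem:EL}
Let $J$ be a positive integrable $C^2$ density on a bounded interval $(a,b)$, with
$\beta$ bounded below near $a$ and bounded above near $b$. Let $\rho>0$, and let
$f\ge0$ be non-constant and absolutely continuous on $[a,b]$, with
$\int f'^2J<\infty$. Suppose that
\begin{equation}\label{eq:weak}
\int f'g'J=\rho\int(f\log f)\,gJ\qquad\text{for all Lipschitz }g.
\end{equation}
Then $f>0$ on $[a,b]$, and $u=\log f\in C^1[a,b]\cap C^2(a,b)$ satisfies
\begin{equation}\label{eq:EL}
u''+\beta u'+u'^2+\rho u=0,\qquad u'(a)=u'(b)=0 .
\end{equation}
\end{lem}

\begin{proof}
By \eqref{eq:weak},
\[
(Jf')(x)=-\rho\int_a^x(f\log f)J=\rho\int_x^b(f\log f)J .
\]
Hence $f\in C^2(a,b)$ and $f''+\beta f'+\rho f\log f=0$. For each $x_1<b$, the
lower bound on $\beta$ gives $J(y)\le CJ(x)$ for $a<y<x\le x_1$. Therefore
$|f'(x)|\le C\rho\int_a^x|f\log f|$ on $(a,x_1]$, so $f'(a+)=0$. Similarly
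$f'(b-)=0$.

Suppose $f(x_0)=0$ with $x_0\in[a,b)$. Then $Jf'$ vanishes at $x_0$, and as before
$|f'(x)|\le C\rho\int_{x_0}^x|f\log f|$ just to the right of $x_0$. There,
$F(x):=\max_{[x_0,x]}f$ satisfies $F(x)\le C'\int_{x_0}^xF|\log F|$. Since
$\int_0 ds/(s|\log s|)$ diverges, Osgood's lemma gives $F=0$ near $x_0$. The same
argument applies to the left of a zero. Thus the zero set of $f$ is open and
closed, hence empty, and \eqref{eq:EL} follows.
\end{proof}

\subsection{Comparison with the symmetric model}

\begin{prop}\label{prop:key}
Let $J$ be $W$-concave on a bounded interval $(a,b)$, let $\rho>0$, and let
$u\in C^1[a,b]\cap C^2(a,b)$ be a non-constant solution of \eqref{eq:EL}. Then
$\rho\ge\LP(W)$.

If moreover $N>1$, $W=W_{K,N,D}$ and $J$ satisfies \eqref{eq:CD}, then
$\rho>\LP(W)$.
\end{prop}

\begin{proof}
The hypotheses are preserved by restriction to a component of $\{u'\ne0\}$ and by
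the reflection $x\mapsto-x$. We may therefore assume that $u'>0$ on $(a,b)$. Put
$R=(b-a)/2$, write $u_\pm=u(z\pm r)$ and $\beta_\pm=\beta(z\pm r)$, and define
\[
\omega(r):=\tfrac12\max_{a+r\le z\le b-r}(u_+-u_-),\qquad 0\le r\le R .
\]
The function $\omega$ is continuous, $\omega(0)=0$, and $\omega>0$ on $(0,R]$.

\medskip\noindent\emph{Step 1: regularity of $\omega$.}
Let $0<r<R$. The $z$-derivative of $u_+-u_-$ equals $u'(a+2r)>0$ at $z=a+r$, and
$-u'(b-2r)<0$ at $z=b-r$. So every maximizing pair $(z,r)$ lies in the open
triangle
\[
\triangle:=\{(z,r):a<z-r<z+r<b\},
\]
and satisfies $u'_+=u'_-$. At such a pair, the $C^2$ function
$t\mapsto\frac12(u(z+t)-u(z-t))$ touches $\omega$ from below at $t=r$.

When $r$ ranges over a compact subset of $(0,R)$, the maximizing pairs form a
compact subset of $\triangle$. The touching functions then have uniformly bounded
second derivatives near the points of contact, so $\omega$ is locally semiconvex
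on $(0,R)$. In particular $\omega$ is twice differentiable a.e., and the singular
part of its distributional second derivative is non-negative. At a point of twice
differentiability, with $z$ a maximizer,
\begin{equation}\label{eq:touch}
\omega'=u'_+=u'_->0,\qquad \omega''\ge\tfrac12(u''_+-u''_-).
\end{equation}
It follows that $\omega$ is Lipschitz on $[0,R]$. Since $z+r\ge a+2r$ and
$u'(b)=0$, it also follows that $\omega'(r)\to0$ as $r\to R$.

\medskip\noindent\emph{Step 2: a linear inequality.}
Subtract \eqref{eq:EL} at $z-r$ from \eqref{eq:EL} at $z+r$. By \eqref{eq:touch}
the quadratic terms cancel, and by \eqref{eq:two}
\[
\omega''\ge-\tfrac12(\beta_+-\beta_-)\,\omega'-\rho\omega\ge-T\omega'-\rho\omega
\qquad\text{a.e.}
\]
Hence $\sigma:=(W\omega')'+\rho W\omega$ is a non-negative measure on $(0,R)$.
Integrate $\omega$ against $\sigma$. The boundary term $W\omega\omega'$ tends to
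$0$ at both ends, by Step 1 and the boundedness of $W$. Thus
\begin{equation}\label{eq:energy}
\int_0^R\omega'^2W+\int_0^R\omega\,d\sigma=\rho\int_0^R\omega^2W .
\end{equation}
Extend $\omega$ by the constant $\omega(R)$ up to $L/2$, and then as an odd
function. The extension is bounded and Lipschitz, and has mean zero with respect
to $W$. Therefore
\[
\LP(W)\int_0^R\omega^2W\le\int_0^R\omega'^2W .
\]
Comparing with \eqref{eq:energy} gives $\rho\ge\LP(W)$, and shows that equality
forces $\sigma=0$.

\medskip\noindent\emph{Step 3: strictness.}
Under the additional hypotheses, assume that $\sigma=0$. Then
$\omega''+T\omega'+\rho\omega=0$ on $(0,R)$, so $\omega$ is real analytic there,
and $\omega'>0$ everywhere by \eqref{eq:touch}. On $\triangle$ define
\[
Z:=u_+-u_--2\omega(r)\le0,\qquad A:=\tfrac12(\beta_+-\beta_-),\qquad
B:=\tfrac12(\beta_++\beta_-)+u'_++u'_- .
\]
We have $Z_z=u'_+-u'_-$ and $Z_r=u'_++u'_--2\omega'$. The equations for $u$ and
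$\omega$ then give
\begin{equation}\label{eq:Z}
\mathcal LZ:=Z_{rr}+AZ_r+BZ_z=2(T-A)\,\omega'-\rho Z\ \ge0 .
\end{equation}
Choose a maximizing pair $(z_0,r_0)$, so that $Z(z_0,r_0)=0$, and choose $r_1>r_0$
with $\{z_0\}\times[r_0,r_1]\subset\triangle$.

We claim that $Z$ vanishes on this segment. This is an instance of Bony's
propagation of maxima \cite{Bon}, and we include the proof. Suppose
$Z(z_0,r_*)<0$ for some $r_*\in(r_0,r_1]$. Put
\[
\psi=r-r_0+\eta-P(z-z_0)^2,\qquad E=\{\psi\ge0,\ r\le r_*\}.
\]
For small $\eta>0$ and large $P$, the compact set $E$ lies in $\triangle$, and
$Z<0$ on $E\cap\{r=r_*\}$. For large $k$, the function $H=e^{k\psi}-1$ satisfies
$\mathcal LH=e^{k\psi}(k^2+kA+kB\psi_z)>0$ on $E$. For small $\epsilon>0$, the
function $Z+\epsilon H$ is non-positive on $\partial E$ and positive at
$(z_0,r_0)$. It thus has an interior maximum in $E$, which contradicts
$\mathcal L(Z+\epsilon H)>0$. The claim follows.

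Along the segment, $Z_z=Z_r=Z_{rr}=0$. Hence $u'_+=u'_-=\omega'$ there, and $A=T$
by \eqref{eq:Z}. The first fact shows that $u_++u_-$ is constant along the
segment, so $u''_++u''_-=0$. The second gives $\beta_++\beta_-=2\beta(z_0)$, by
Lemma \ref{lem:two}. Adding the equations \eqref{eq:EL} at $z_0\pm r$, we find
that $\omega'^2+\beta(z_0)\omega'$ is constant on $[r_0,r_1]$. So $\omega'$ is
constant on $[r_0,r_1]$, and by analyticity on $(0,R)$. This is impossible, since
$\omega'>0$ and $\omega'(R-)=0$.
\end{proof}

\begin{thm}\label{thm:1d}
Every integrable $W$-concave density $J$ satisfies $\LS(J)\ge\LP(W)$.
\end{thm}

\begin{proof}
By exhaustion we may assume that $J$ is a positive $C^2$ probability density on a
compact interval $[a,b]$. Let $\rho>\LS(J)$. Then
\[
\inf\Big\{\int f'^2J-\rho\int(f^2\log|f|)J\ :\ f\in H^1,\ \int f^2J=1\Big\}<0 .
\]
Under the constraint,
$\int(f^2\log|f|)J\le\log\|f\|_\infty\le C+\log(1+\|f'\|_{L^2})$. Minimizing
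sequences are therefore bounded in $H^1$, which embeds compactly in $C[a,b]$, and
the infimum is attained by some $f\ge0$. This $f$ is non-constant, because the
infimum is negative.

For some multiplier $c\in\R$ we have $\int f'g'J=\int(\rho f\log f+cf)gJ$ for all
Lipschitz $g$. Hence $e^{c/\rho}f$ satisfies \eqref{eq:weak}. Lemma \ref{lem:EL}
and Proposition \ref{prop:key} give $\rho\ge\LP(W)$. Now let
$\rho\downarrow\LS(J)$.
\end{proof}

\begin{remk}
If $T$ is concave on $[0,L/2)$, then $T(z+r)-T(z-r)$ is non-increasing in $|z|$,
so $W$ is itself $W$-concave. Theorem \ref{thm:1d} then gives $\LS(W)=\LP(W)$.
This applies, for example, to $W=e^{-x^4+cx^2}$ on $\R$, for every $c\in\R$.
\end{remk}

\section{Sharp estimates: the log-Sobolev inequality}\label{sec:LS}

\begin{proof}[Proof of Theorem \ref{thm:main} (1)]
If $K\le0$ and $D=\infty$, uniform densities on long intervals show that all
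three constants vanish. Otherwise $W=W_{K,N,D}$ is admissible. Lemma
\ref{lem:two}, Theorem \ref{thm:1d} and Lemma \ref{lem:red} give
$\LS(M)\ge\LP(W)$.

Conversely, for $d<D_\delta$ the interval $[-d/2,d/2]$ with density $W$ is a CWRM
satisfying $CDD(K,N,D)$. Testing it with a fixed function and letting
$d\uparrow D_\delta$ gives $\lambda_{K,N,D}\le\LP(W)$. Altogether
\[
\LP(W)\le\rho_{K,N,D}\le\lambda_{K,N,D}\le\LP(W).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} (2)]
Write $\lambda=\lambda_{K,N,D}>0$, and suppose that a non-constant $f$ gives
equality. Since $M$ is connected, $|f|$ is also non-constant, so we may assume
$f\ge0$ and $\int f^2d\mu=1$. Equality then holds throughout \eqref{eq:chain}
with $C=\lambda$.

As $f\not\equiv1$, there is a needle on which $f_\alpha$ is non-constant,
$\int f_\alpha^2J_\alpha=1$, and equality holds in the log-Sobolev inequality with
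constant $\lambda$. Thus $f_\alpha$ minimizes the non-negative functional
$\int g'^2J_\alpha-\frac\lambda2Ent_{J_\alpha}(g^2)$ over Lipschitz $g$. Its first
variation is \eqref{eq:weak} with $\rho=\lambda$.

The needle is bounded and $\beta'\le-K$, so Lemma \ref{lem:EL} applies. The second
part of Proposition \ref{prop:key} now gives $\lambda>\lambda$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:geom}]
(1) The inequality is the case $K=0$, $N=\infty$ of Theorem \ref{thm:main}. By
Rothaus \cite{Rot}, on a closed manifold either $\LS=\LP$, or $\LS$ is attained
by a non-constant smooth function. If $\LS=\pi^2/D^2$, the second alternative is
excluded by Theorem \ref{thm:main} (2), so $\LP=\pi^2/D^2$. By Hang--Wang
\cite{HW}, the only closed manifolds with $Ric\ge0$ and $\LP=\pi^2/D^2$ are
circles. Conversely, on a circle $\pi^2/D^2\le\LS\le\LP=\pi^2/D^2$.

(2) Cavalletti and Mondino \cite[\S1.3 and \S6]{CM} prove that the log-Sobolev
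constant of such a space is at least the infimum of $\LS(J)$ over all
$CDD(K,N,D)$-needles. By Lemma \ref{lem:two} and Theorem \ref{thm:1d}, this
infimum is at least $\lambda_{K,N,D}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:euclid}]
By exhaustion we may replace $\Omega$ by a smooth compact convex subset. Let
$f\ge0$ with $\int f^2d\mu=1$. Apply Theorem \ref{thm:loc} to the normalized
Lebesgue measure, which satisfies $CDD(0,\infty,L)$, with $h=(f^2-1)e^{-V}$. The
needles $J_\alpha$ are log-concave densities on segments. Hence each
$J_\alpha e^{-V}$ is $W$-concave, and $f^2$ has mean $1$ with respect to it. Apply
Theorem \ref{thm:1d} to these densities and integrate as in \eqref{eq:chain}.

For the ground state, \cite[Theorem 1.5]{AC1} states that
\[
\Big\langle\nabla\log\phi_0(y)-\nabla\log\phi_0(x),\frac{y-x}{|y-x|}\Big\rangle
\le-\frac{2\pi}{D}\tan\frac{\pi|y-x|}{2D}.
\]
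This is our hypothesis for $e^{-V}=\phi_0^2$, $L=D$ and $W=\cos^2(\pi x/D)$. The
first non-constant eigenfunction of this $W$ is $\sin(\pi x/D)$, so
$\LP(W)=3\pi^2/D^2$. An interval with $U=0$ shows that the constant is sharp.
\end{proof}

\section{The range $N<1$}\label{sec:neg}

Put $m=1-N>0$ and write $J=\varphi^{-m}$. Then \eqref{eq:CD} takes either of the
equivalent forms
\[
\varphi''+\delta\varphi\ge0,\qquad \beta'\le\beta^2/m+m\delta .
\]
The function $\kappa$ is non-increasing and left-continuous. For $d<l_\delta$,
$\kappa(d)$ is attained by the radial eigenfunction $\Psi\in C^2[0,d]$, which
satisfies
\[
(\si^m\Psi')'=-\kappa(d)\,\si^m\Psi,\qquad \Psi>0\text{ on }[0,d),\qquad
\Psi'\le0,\qquad\Psi'(0)=\Psi(d)=0 .
\]

\subsection{Extremal sequences}

Fix $d<D_\delta$, $0<\eta<d/2$, and a non-zero smooth function $\vartheta\ge0$
supported in $[\eta,2\eta]$. On $[0,d]$ define
\[
\varphi_0(x)=\int_0^x\si(x-t)\vartheta(t)\,dt,\qquad
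J_\epsilon=\big(\varphi_0+\epsilon\,\co(x-d/2)\big)^{-m}.
\]
Then $\varphi_0\ge0$ and $\varphi_0''+\delta\varphi_0=\vartheta\ge0$, so
$J_\epsilon$ defines a CWRM satisfying $CDD(K,N,D)$. On $[0,\eta]$ we have
$\varphi_0=0$, so the total mass $M_\epsilon$ of $J_\epsilon$ tends to infinity as
$\epsilon\to0$. On $[2\eta,d]$ we have $\varphi_0=c\,\si(x-t_\eta)$ for some $c>0$
and $t_\eta\in(\eta,2\eta)$, and $J_\epsilon\to\varphi_0^{-m}$ uniformly.

\begin{proof}[Proof of Theorem \ref{thm:main} (3)]
Let $f\not\equiv0$ be Lipschitz and vanish on $[0,2\eta]$. As $\epsilon\to0$, the
energy $\int f'^2J_\epsilon$ stays bounded, while
\[
\int(f^2\log f^2)J_\epsilon-\Big(\int f^2J_\epsilon\Big)
\log\Big(\frac{1}{M_\epsilon}\int f^2J_\epsilon\Big)\longrightarrow\infty .
\]
Hence $\LS(J_\epsilon)\to0$.
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorem \ref{thm:poi}]
For the same $f$,
$\int f^2J_\epsilon-M_\epsilon^{-1}(\int fJ_\epsilon)^2\to\int f^2\varphi_0^{-m}$.
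Letting $\epsilon\to0$ and then $\eta\to0$, we obtain
\[
\lambda_{K,N,D}\le\frac{\int_0^df'^2\,\si^{-m}}{\int_0^df^2\,\si^{-m}}
\]
for every non-zero Lipschitz $f$ vanishing near $0$. Take $f=(F-\tau)_+$ with
$F=-\si^m\Psi'$, and let $\tau\downarrow0$. Since $F'=\kappa(d)\si^m\Psi$, the
quotient tends to
\[
\frac{\kappa(d)^2\int\Psi^2\si^m}{\int\Psi'^2\si^m}=\kappa(d).
\]
Letting $d\uparrow D_\delta$ gives $\lambda_{K,N,D}\le\kappa(D_\delta)$.

Now let $D>l_\delta$, so that $\delta>0$. Let $\varphi_1$ be a mollification of
$\si1_{[0,l_\delta]}$ whose support lies in the interior of a compact interval $I$
of length at most $D$. Then $\varphi_1\ge0$ and $\varphi_1''+\delta\varphi_1\ge0$,
so $(\varphi_1+\epsilon)^{-m}$ satisfies \eqref{eq:CD} on $I$. This density equals
$\epsilon^{-m}$ near both ends of $I$. Take a Lipschitz function which is $-1$ at
one end and $1$ at the other, with derivative supported in $\{\varphi_1>0\}$. Its
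Rayleigh quotient is $O(\epsilon^m)$, so $\lambda_{K,N,D}=0$.
\end{proof}

\subsection{The lower bound}

We compare with a model density at the nodal point, in the manner of
\cite{Kro,BQ}, and then use a Liouville transformation, as in \cite{PW,Cal}. The
new feature for $m<1$ is that the model density may blow up before its
eigenfunction reaches a critical point.

\begin{proof}[Proof of the lower bound in Theorem \ref{thm:poi}]
Here $0<m\le2$ and $D\le l_\delta$. By Lemma \ref{lem:red} it suffices to treat a
positive $C^2$ density $J=\varphi^{-m}$ satisfying \eqref{eq:CD} on a compact
interval $[a,b]$ with $b-a<D$. Let $\lambda=\LP(J)$, and let $u$ be the
corresponding Neumann eigenfunction, with $u'>0$ on $(a,b)$. Translate so that
$u(0)=0$.

\medskip\noindent\emph{Step 1: reduction to a model density.}
Let $\bar\varphi$ solve $\bar\varphi''+\delta\bar\varphi=0$ with the same initial
data at $0$ as $\varphi$, and put $\bar\beta=-m\bar\varphi'/\bar\varphi$. Let
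$\bar u$ solve
\[
\bar u''+\bar\beta\bar u'+\lambda\bar u=0,\qquad\bar u(0)=0,\quad\bar u'(0)=1 .
\]
Let $(\bar a,\bar b)$ be the maximal interval around $0$ on which $\bar\varphi>0$
and $\bar u'>0$.

Suppose $\bar b>b$. Riccati comparison gives $\beta\le\bar\beta$ on $[0,b]$. On
$[0,b)$ the function $y=u/u'\ge0$ then satisfies
\[
y'=1+\beta y+\lambda y^2\le1+\bar\beta y+\lambda y^2 ,
\]
while $\bar u/\bar u'$ solves the corresponding equation. So
$y\le\bar u/\bar u'$, which is bounded on $[0,b]$. This contradicts
$y(b-)=\infty$. Hence $\bar b\le b$, and symmetrically $\bar a\ge a$.

Put $d=\bar b-\bar a<D$. It suffices to prove $\lambda\ge\kappa(d)$. Translate
$(\bar a,\bar b)$ to $(0,d)$. The function $G=\bar\varphi^{-m}\bar u'$ is positive
there and satisfies
\[
G'=-\lambda\bar\varphi^{-m}\bar u,\qquad
(\bar\varphi^mG')'=-\lambda\bar\varphi^mG .
\]
It vanishes at each endpoint where $\bar\varphi>0$. Since $d<l_\delta$, the
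function $\bar\varphi$ vanishes at no more than one endpoint.

\medskip\noindent\emph{Step 2: $\bar\varphi$ vanishes at an endpoint.}
After a reflection and a rescaling, $\bar\varphi=\si$. Then $G(d)=0$, and $G'>0$
near $0$ because $\bar u<0$ there. For small $\epsilon>0$, Green's formula gives
\[
(\lambda-\kappa(d))\int_\epsilon^dG\Psi\,\si^m
=\big[\si^m(G'\Psi-G\Psi')\big](\epsilon)\ge0 .
\]

\medskip\noindent\emph{Step 3: $\bar\varphi>0$ on $[0,d]$.}
The function $w=\bar\varphi^{m/2}G$ vanishes at $0$ and $d$, and solves
\[
-w''+\mathcal V_{\bar\varphi}\,w=\lambda w,\qquad
\mathcal V_{\bar\varphi}:=\frac{(\bar\varphi^{m/2})''}{\bar\varphi^{m/2}}
=-\frac{m\delta}{2}-\frac{m(2-m)}{4}\Big(\frac{\bar\varphi'}{\bar\varphi}\Big)^2 .
\]
Put $Q=(\co/\si)^2$. We claim that, after a reflection if necessary,
\begin{equation}\label{eq:pot}
\int_0^d(\bar\varphi'/\bar\varphi)^2w^2\le\int_0^dQ\,w^2 .
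\end{equation}
There are three cases.
\begin{itemize}
\item If $\delta\le0$ and $\bar\varphi$ has no zero on $\R$, then
$(\bar\varphi'/\bar\varphi)^2\le|\delta|\le Q$.
\item If $\delta\le0$ and $\bar\varphi$ has a zero, then up to reflection
$(\bar\varphi'/\bar\varphi)^2=Q(x+t)$ with $t>0$, and $Q$ is decreasing.
\item If $\delta>0$, then $(\bar\varphi'/\bar\varphi)^2=Q(x+t)$ with
$0<t<l_\delta-d$. Since $Q$ is convex on $(0,l_\delta)$, this is bounded by a fixed
convex combination of $Q(x)$ and $Q(x+l_\delta-d)=Q(d-x)$. One of these two
functions gives \eqref{eq:pot}.
\end{itemize}
The function $g=\si^{m/2}\Psi$ is positive on $(0,d)$ and solves
$-g''+\mathcal V_{\si}g=\kappa(d)g$. Since $m\le2$, \eqref{eq:pot} yields
\[
(\lambda-\kappa(d))\int_0^dw^2\ \ge\
\int_0^d\big(w'^2+(\mathcal V_{\si}-\kappa(d))w^2\big)
=\int_0^dg^2\big((w/g)'\big)^2\ \ge0 .
\]
In the last identity, the boundary term $w^2g'/g$ vanishes because $w$ vanishes to
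first order at both ends, while $g'/g$ has simple poles there.
\end{proof}

\section{Sobolev and Beckner inequalities}\label{sec:sob}

The change of unknown below combines a Liouville transformation with a power
substitution of the kind used by Bidaut-V\'eron and V\'eron \cite{BV}.

\begin{proof}[Proof of Theorem \ref{thm:sob}]
By Lemma \ref{lem:red}, consider a positive $C^2$ probability density $J$
satisfying \eqref{eq:CD} on a compact interval of length at most $D$. Suppose
that \eqref{eq:sob} fails when its constant is replaced by some $\lambda>0$. We
must show that $\lambda\ge\pi^2/D^2+K/2$.

Minimize $\int f'^2J+\lambda(\int f^2J-1)/(q-2)$ subject to $\int|f|^qJ=1$. The
functional is coercive on $H^1$; for $q<2$ this follows from
$\|f\|_2^2\le\epsilon\|f'\|_2^2+C_\epsilon\|f\|_q^2$. Its minimum is negative, so
there is a non-constant minimizer $f\ge0$. It is $C^2$, satisfies Neumann
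conditions, and solves $-f''-\beta f'+\lambda f/(q-2)=cf^{q-1}$. Integration
against $J$ shows that $c$ has the sign of $q-2$. After multiplying $f$ by a
positive constant,
\begin{equation}\label{eq:ELq}
f''+\beta f'+F(f)=0,\qquad F(f):=\lambda\,\frac{f^{q-1}-f}{q-2}.
\end{equation}

Let $(a,b)$ be a component of $\{f'\ne0\}$; on it $f>0$. Put
\[
\gamma=\frac{q-1}{3},\qquad p=\frac{f'}{f},\qquad s=\frac{f''}{f'},\qquad
w=|f'|\,f^{-\gamma}\sqrt J .
\]
Then $w\to0$ at $a$ and $b$. This is clear at an endpoint where $f>0$. By ODE
uniqueness, $f$ can vanish at an endpoint only if $q<2$. In that case, integrating
$(J^2f'^2)'=-2J^2F(f)f'$ from the endpoint gives $f'^2\le Cf^q$, and $q/2>\gamma$.

We have $F'(f)=\lambda+3\gamma F(f)/f$ and $F(f)/f=-p(s+\beta)$. Differentiating
\eqref{eq:ELq} therefore gives
\[
s'+s^2+\beta s+\beta'+\lambda=3\gamma p(s+\beta).
\]
Using $p'=ps-p^2$ and $w'/w=s-\gamma p+\beta/2$, and then \eqref{eq:CD}, we obtain
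\begin{align*}
\frac{w''}{w}+\lambda
&=-\frac{\beta'}2+\frac{\beta^2}4+2\gamma\beta p+\gamma(1+\gamma)p^2\\
&\ge\frac K2+\Big(\frac1{2(N-1)}+\frac14-\frac{\gamma}{1+\gamma}\Big)\beta^2
\ \ge\ \frac K2 ,
\end{align*}
because $\gamma/(1+\gamma)=(q-1)/(q+2)$.

For $0<k<\pi/D$, the ratio $w/\cos\big(k(x-\frac{a+b}2)\big)$ has an interior
maximum, at which $w''/w\le-k^2$. Hence $\lambda\ge k^2+K/2$, and we let
$k\uparrow\pi/D$.

Linearizing \eqref{eq:sob} at $f=1$ gives the Poincar\'e inequality with the same
constant. The uniform density on $[0,D]$ therefore shows sharpness when $K=0$.
\end{proof}

\section{Epilogue}

Theorems \ref{thm:old}, \ref{thm:main} and \ref{thm:poi} determine $\rho_{K,N,D}$
and $\lambda_{K,N,D}$ throughout the range $1\ne N\in(-\infty,1)\cup[n,\infty]$ of
the localization theorem. (For $N\le0$ and $D\ge l_\delta$ with $\delta>0$, it is
shown in \cite{Cal} that $\lambda_{K,N,D}=0$.)

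As in \cite{Cal}, our examples for sharpness are 1-dimensional. For $N>1$, since
$\LS\le\LP$, any sequence of $n$-dimensional manifolds showing the sharpness of
the Poincar\'e bound also shows the sharpness of the log-Sobolev bound in
dimension $n$. For $N<1$ we have not constructed examples in each fixed dimension.

Theorem \ref{thm:sob} is less complete than the other results. We do not claim
that its range of $q$ is optimal, and we do not know for which $q$ its constant
can be replaced by $\lambda_{K,N,D}$ when $K\ne0$.

\end{document}
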